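\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spe}{sp}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\PP}{\mathbb{P}}
\let\phi\varphi

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
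\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Integral de Rham cohomology of semistable models]{Integral de Rham Cohomology of Semistable Models Depends Only on the Generic Fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a semistable or polystable formal scheme over the ring of integers of any complete nonarchimedean field, we show that the logarithmic Hodge and de Rham cohomology, torsion included, depend only on the rigid generic fiber and are functorial in it. This removes the torsion-freeness hypothesis from a theorem of \v{C}esnavi\v{c}ius and Koshikawa. We deduce it from an integral form of Tate's acyclicity theorem: the sheaf $\mathcal{O}^+$ and the sheaves of integral differential forms have no higher cohomology on an affinoid with an affine polystable model. The proof does not use resolution of singularities.
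\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results} \label{MainResults}
Let $k$ be a field which is complete for a nontrivial nonarchimedean absolute value. Let $\cO$ be its ring of integers and $\fm$ the maximal ideal, and fix a nonzero $\pi \in \fm$. A semistable model of a smooth proper variety $X$ over $k$ gives an integral structure on the de Rham cohomology of $X$, by means of the logarithmic de Rham complex. Such a model is far from unique, and a morphism of varieties need not extend to given models. The problem we solve is to show that the integral structure is nevertheless an invariant of $X$. Over $p$-adic fields this was proved by \v{C}esnavi\v{c}ius and Koshikawa \cite{CK} for models with torsion-free cohomology.

We work with formal models, always assumed flat and locally topologically of finite presentation over $\cO$. By a \emph{chart} we mean an affine formal scheme with an \'etale map to a finite product of formal schemes of the form
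$$\Spf \cO\langle x_0, \ldots, x_r\rangle/(x_0 \cdots x_r - a), \qquad 0 \neq a \in \cO.$$
A formal scheme $\fX$ is \emph{polystable} if it has an \'etale cover by charts. Since $a$ may be a unit, smooth and semistable formal schemes are polystable. We regard the generic fiber $X$ as an adic space with its analytic topology, and we write $\spe \colon X \to \fX$ for the specialization map. Let $\Omega^1_{\fX, \log} \subset \spe_* \Omega^1_X$ be the locally free sheaf spanned on each chart by the forms $\dlog x_i$. Its exterior powers $\Omega^j_{\fX,\log}$ form the logarithmic de Rham complex, whose cohomology we denote by $R\Gamma_{\log \mathrm{dR}}(\fX)$.

On any rigid space $X$ over $k$, let $\Omega^{j,+}_X \subset \Omega^j_X$ be the subsheaf generated by the local sections
$$a \, \dlog f_1 \wedge \cdots \wedge \dlog f_j, \qquad a \in \cO_X^+, \quad f_i \in \cO_X^\times.$$
In particular $\Omega_X^{0,+} = \cO_X^+$. No model enters this definition.

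\begin{thm} \label{acyclic}
Let $\fX$ be a polystable formal scheme with generic fiber $X$. For every $j \geq 0$ we have
$$\spe_* \Omega^{j,+}_X = \Omega^j_{\fX,\log}, \qquad \qquad R^i \spe_* \Omega^{j,+}_X = 0 \ \text{ for } i > 0.$$
If $\fX$ is affine then $H^i(X, \Omega^{j,+}_X) = 0$ for all $i > 0$.
\end{thm}

There is no restriction on the characteristic of $k$, on its residue field, or on its value group. Theorem \ref{acyclic} identifies $R\Gamma_{\log \mathrm{dR}}(\fX)$ with $R\Gamma(X, \Omega^{\bullet,+}_X)$, and this gives the following.

\begin{thm} \label{functorial}
Let $\fX$ and $\fY$ be polystable formal schemes with generic fibers $X$ and $Y$. Every morphism of rigid spaces $g \colon X \to Y$ over $k$ induces maps
$$R\Gamma(\fY, \Omega^j_{\fY,\log}) \to R\Gamma(\fX, \Omega^j_{\fX,\log}), \qquad R\Gamma_{\log \mathrm{dR}}(\fY) \to R\Gamma_{\log \mathrm{dR}}(\fX)$$
in the derived category of $\cO$-modules. They are compatible with composition, cup products, Hodge filtrations, and pullback on the cohomology of the generic fibers. They are isomorphisms if $g$ is an isomorphism.

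If $g$ extends to $f \colon \fX \to \fY$ then these maps are the pullbacks along $f$. If in addition $g$ is an isomorphism then $\Omega^j_{\fY,\log} \xrightarrow{\sim} Rf_* \Omega^j_{\fX,\log}$.
\end{thm}

\begin{cor} \label{lattice}
Suppose $k$ is discretely valued, and let $X$ be a smooth proper $k$-scheme with a proper semistable model $\mathcal{X}$. The $\cO$-modules $H^i(\mathcal{X}, \Omega^j_{\mathcal{X},\log})$ and $H^i_{\log \mathrm{dR}}(\mathcal{X})$ are canonically independent of $\mathcal{X}$ and functorial in $X$. The same is true of the lattices which they span in $H^i(X, \Omega^j_X)$ and $H^i_{\mathrm{dR}}(X)$.
\end{cor}

Because Theorem \ref{acyclic} is a statement about complexes, we can reduce it modulo $\fm$. Write $\fX_s$ for the special fiber of $\fX$.

\begin{cor} \label{special}
Let $\fX$ be proper and polystable. The logarithmic Hodge--de Rham spectral sequence of $\fX_s$ depends only on the generic fiber $X$, functorially. If $\cO/\fm$ is algebraically closed of characteristic $p > 0$, then so do the groups $H^i_{\textnormal{\'et}}(\fX_s, \mathbb{F}_p)$.
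\end{cor}

\subsection{Connections with earlier work}
The proof in \cite{CK} extends the $A_{\inf}$-cohomology of Bhatt, Morrow, and Scholze \cite{BMS} to the semistable case. It recovers $H^i_{\log \mathrm{dR}}$ from the $p$-adic \'etale cohomology of the generic fiber, under the assumption that $H^i_{\log \mathrm{dR}}$ and $H^{i+1}_{\log \mathrm{dR}}$ are torsion-free. Corollary \ref{lattice} removes this assumption, and it also covers Hodge cohomology and equal characteristic. Our method does not use $p$-adic Hodge theory, and we make no claim about the $A_{\inf}$-cohomology itself.

The cohomology of sheaves of bounded functions on affinoids was studied by Bartenwerfer \cite{Bar}, who proved vanishing on polydiscs, and by van der Put \cite{vdP}, who treated more general domains by fibering them in curves. We follow van der Put in reducing to one variable, and the case $j = 0$ of Theorem \ref{acyclic} is close to these results. It is also an analogue of the theorem of Chatzistamatiou and R\"ulling \cite{CR} that $Rf_*\cO = \cO$ for a projective birational morphism of excellent regular schemes. Our main contribution is the case $j > 0$.

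The sheaves $\Omega^{j,+}_X$ are closely related to Temkin's K\"ahler seminorm \cite{Temkin} and to H\"ubner's logarithmic differentials on discretely ringed adic spaces \cite{Hubner}. One would usually compare two models by resolution of singularities and weak factorization. Ertl, Shiho, and Sprang \cite{ESS} assume statements of this kind in their study of integral cohomology of open varieties in characteristic $p$. We avoid them by computing on the limit of all models.

\subsection{Traces and partial fractions} \label{IntroTrace}
Fibering in curves leads to the projective line over an arbitrary valued field $(K, K^+)$ containing $k$. This field may have higher rank, an imperfect residue field, and extensions with defect. Call a form in $\Omega^j_{K/k}$ \emph{integral} if it lies in the $K^+$-module $\Omega^{j,+}_K$ spanned by the $\dlog f_1 \wedge \cdots \wedge \dlog f_j$ with $f_i \in K^\times$. Our conventions on valued fields are in Section \ref{Fields}.

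A bound on a function can be checked over an algebraic closure of $K$. This fails for forms. For instance, in residue characteristic $p \neq \operatorname{char} k$ the form $p^{-1}\dlog f$ becomes integral once we adjoin a $p$th root of $f$. We use the following instead.

\begin{thm} \label{trace}
Let $K$ be a valued field and $L/K$ a finite separable extension. If $\omega \in \Omega^j_{L/k}$ is integral for every extension of the valuation to $L$, then $\Tr_{L/K}(\omega)$ is integral.
\end{thm}

Cauchy's formula expresses the value at $y$ of a principal part of a form $\omega$ as a sum of residues of $\omega(z) \wedge \dlog(z-y)$. The kernel $\dlog(z-y)$ is integral for every valuation. Together with Theorem \ref{trace}, this shows that partial fraction decomposition preserves integrality, which is the vanishing statement we need in one variable.

\subsection{Outline}
In Section \ref{Fields} we study integral forms on valued fields and prove Theorem \ref{trace}. In Section \ref{Sheaves} we describe the quotient $\Omega^j_X/\Omega^{j,+}_X$ algebraically and show that its cohomology commutes with \'etale base change on the model. Section \ref{Line} treats the projective line and annuli. In Section \ref{Polystable} we build every chart from annuli and \'etale maps, and we prove the results of Section \ref{MainResults}.

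\section{Integral forms on valued fields} \label{Fields}
All modules of K\"ahler differentials are taken relative to $k$ unless we indicate otherwise, and $\Omega^j = 0$ for $j<0$. A \emph{valued field} is a field $K \supset k$ with a valuation ring $K^+ \supset \cO$ such that $\pi$ is not a unit of $K^+$ and $K = K^+[1/\pi]$. A \emph{morphism} $K \to L$ of valued fields is a $k$-algebra map which sends $K^+$ into $L^+$. We do not require $K^+ \to L^+$ to be local. We will often use that torsion-free $K^+$-modules are flat, and are free if they are finitely generated.

Define $\Omega^{j,+}_K$ as in Section \ref{IntroTrace}, and put
$$Q^j(K) := \Omega^j_K/\Omega^{j,+}_K.$$
Both are functorial in $K$. Since $da = a \dlog a$ for $a \neq 0$, we have $d(K^+) \subset \Omega^{1,+}_K$ and $\Omega^j_K = \Omega^{j,+}_K[1/\pi]$.

\subsection{Change of field}

\begin{lem} \label{gauss}
Give $K(u)$ the Gauss valuation, and let $V$ be its valuation ring.
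\begin{enumerate}[{\normalfont (i)}]
\item We have $\Omega^{j,+}_{K(u)} = (V \otimes_{K^+} \Omega^{j,+}_K) \oplus (V \otimes_{K^+} \Omega^{j-1,+}_K) \wedge \dlog u$.
\item A finite sum $\sum_{n \in \mathbb{Z}} u^n \theta_n$ with $\theta_n \in \Omega^j_K$ lies in $V \otimes_{K^+} \Omega^{j,+}_K$ if and only if every $\theta_n$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
The group $K(u)^\times$ is generated by $K^\times$ and the polynomials $P = \sum c_n u^n \in K^+[u]$ with a unit coefficient. Such a $P$ is a unit of $V$, and $dP = \sum u^n dc_n + \sum n c_n u^n \dlog u$. This proves (i).

For (ii), suppose the sum lies in $V \otimes N$ with $N \subset \Omega^{j,+}_K$ finitely generated. A basis of $N$ extends to a $K$-basis of $\Omega^j_K$. The coordinates of the sum along the basis of $N$ lie in $V \cap K[u^{\pm 1}] = K^+[u^{\pm 1}]$, and the others vanish. Hence $\theta_n \in N$. The converse is clear.
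\end{proof}

Recall that a local ring $L^+$ of an \'etale $K^+$-algebra is a valuation ring, and that its fraction field satisfies $L^\times = K^\times \cdot (L^+)^\times$. This is \cite[Tag 0ASJ]{Stacks}, applied to a localization of $K^+$.

\begin{lem} \label{tame}
Let $K \to L$ be a morphism of valued fields of one of the following kinds:
\begin{enumerate}[{\normalfont (a)}]
\item $L^+$ is a local ring of an \'etale $K^+$-algebra;
\item $L^+ \cap K = K^+$ and $L = K(\gamma)$ with $\gamma^\ell = c \in K^\times$, where $\ell$ is a prime invertible in $K^+$ and $|c| \notin |K^\times|^\ell$.
\end{enumerate}
Then $\Omega^{j,+}_L = L^+ \otimes_{K^+} \Omega^{j,+}_K$ and $Q^j(L) = L^+ \otimes_{K^+} Q^j(K)$.
\end{lem}

\begin{proof}
As $L/K$ is finite separable we have $\Omega^j_L = L^+ \otimes_{K^+} \Omega^j_K$. By flatness it suffices to show that $\dlog b \in L^+ \cdot \Omega^{1,+}_K$ for all $b \in L^\times$.

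In case (a) we may assume that $b$ is a unit of $L^+$. Then $db \in L^+ \cdot d(K^+)$ because $\Omega^1_{L^+/K^+} = 0$.

In case (b) write $b = \sum_{0 \leq i < \ell} b_i \gamma^i$ with $b_i \in K$. The nonzero terms have distinct absolute values, so each $b_i\gamma^i/b$ lies in $L^+$. Now use
$$\dlog b = \sum_{b_i \neq 0} \frac{b_i \gamma^i}{b} \Big(\dlog b_i + \frac{i}{\ell} \dlog c\Big). \qedhere$$
\end{proof}

Let $\widehat{K}^+$ be the $\pi$-adic completion of $K^+$. It is the valuation ring of the valued field $\widehat{K} = \widehat{K}^+[1/\pi]$. Let $N^j$ be the $\pi$-adic completion of $\Omega^{j,+}_K$. It has no $\pi$-torsion, and $N^j[1/\pi]/N^j = Q^j(K)$.

\begin{lem} \label{completion} \leavevmode
\begin{enumerate}[{\normalfont (i)}]
\item The derivation $d$ extends to a continuous $k$-derivation $\widehat{K} \to N^1[1/\pi]$. The induced map $\Omega^j_{\widehat{K}} \to N^j[1/\pi]$ sends integral forms into $N^j$.
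\item If $K \subset L \subset \widehat{K}$ and $L^+ = L \cap \widehat{K}^+$, then $Q^j(K) \to Q^j(L)$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
We obtain the extension by completing the $\cO$-linear map $d \colon K^+ \to \Omega^{1,+}_K$. The wedge products extend in the same way. For each $n \geq 1$, any $f \in \widehat{K}^\times$ can be written as $f'(1 + \pi^n b)$ with $f' \in K^\times$ and $b \in \widehat{K}^+$. Then
\begin{equation} \label{approx}
\dlog f = \dlog f' + \pi^n (1 + \pi^n b)^{-1} db.
\end{equation}
This proves (i), and (i) provides a left inverse of the map in (ii). If $f \in L^\times$ then $b \in L^+$ and (\ref{approx}) holds in $\Omega^1_L$. Since also $L^+ = K^+ + \pi^n L^+$, the map $\Omega^{j,+}_K \to \Omega^{j,+}_L/\pi^n$ is surjective for all $n$. Thus the map in (ii) is surjective.
\end{proof}

\subsection{Traces}
For $L/K$ finite separable, the trace on $\Omega^j_L = L \otimes_K \Omega^j_K$ is $\Tr_{L/K} \otimes \mathrm{id}$. Over a separable closure it is the sum of the conjugates of a form.

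\begin{proof}[Proof of Theorem \ref{trace}]
Let $p$ be the characteristic exponent of the residue field of $K^+$.

\emph{Reduction to $K$ henselian with pro-$p$ Galois group.} Extend the valuation to a separable closure of $K$, and let $K^t$ be the fixed field of the wild inertia group. We use the following facts from ramification theory \cite[Ch. 5]{EP}. The field $K^t$ is henselian and its absolute Galois group is pro-$p$, which means trivial if $p = 1$. It is a union of towers of extensions of type (b) over the strict henselization of $K$, and the latter is a union of extensions of type (a).

Lemma \ref{tame} therefore gives $Q^j(K^t) = (K^t)^+ \otimes_{K^+} Q^j(K)$. By faithful flatness $Q^j(K) \to Q^j(K^t)$ is injective. Write $L \otimes_K K^t = \prod_i L_i$. The valuation of $L_i$ restricts on $L$ to an extension of the valuation of $K$, so $\omega$ is integral in each $L_i$. As $\Tr_{L/K}(\omega) = \sum_i \Tr_{L_i/K^t}(\omega)$, we may replace $K$ by $K^t$. If $p = 1$ we are done.

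\emph{Reduction to $[L:K] = p$.} An open subgroup of a pro-$p$ group is joined to the whole group by a chain of subgroups of successive index $p$. Each intermediate field is again henselian with pro-$p$ Galois group, and traces are transitive. So we may assume $[L:K] = p$. The ring $L^+$ is integral over $K^+$, which settles the case $j = 0$.

\emph{Reduction to $j = 1$.} We use an argument of Bass and Tate \cite{BT}. Write $L = K(\gamma)$. Polynomials of degree less than $p$ split over $K$, so $L^\times$ is generated by $K^\times$ and the elements $\gamma - c$ with $c \in K$. Let $x \neq y$ be two such elements and put $e = x - y \in K^\times$. Then $d(x/e) = d(y/e)$, so $\dlog(x/e) \wedge \dlog(y/e) = 0$. In other words,
$$\dlog x \wedge \dlog y = \dlog(x/y) \wedge \dlog e.$$
It follows that $\Omega^{j,+}_L$ is additively generated by the forms $a \dlog b \wedge \theta$ with $a \in L^+$, $b \in L^\times$, and $\theta \in \Omega^{j-1,+}_K$. The trace of such a form is $\Tr_{L/K}(a \dlog b) \wedge \theta$.

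\emph{Proof when $j = 1$.} The $K^+[a]$-submodule of $L$ generated by a $K$-basis is finite, hence free, over $K^+$. In a basis of this module, multiplication by $a$ and by $b$ is given by commuting matrices $\alpha \in M_p(K^+)$ and $\beta \in \GL_p(K)$. We claim that
\begin{equation} \label{matrixtrace}
\Tr_{L/K}(a \dlog b) = \tr(\alpha \beta^{-1} d\beta).
\end{equation}
Over a separable closure we have $\alpha = P\alpha_0 P^{-1}$ and $\beta = P \beta_0 P^{-1}$, where $\alpha_0$ and $\beta_0$ are the diagonal matrices of conjugates of $a$ and $b$. Then $d\beta = P (d\beta_0) P^{-1} + [(dP) P^{-1}, \beta]$. The commutator contributes zero to the right side of (\ref{matrixtrace}), because $\alpha\beta^{-1}$ commutes with $\beta$. This proves the claim.

Row and column operations over the valuation ring $K^+$ give $\beta = U_1 D U_2$ with $U_1, U_2 \in \GL_p(K^+)$ and $D$ diagonal. Thus
$$d\beta = (dU_1) U_1^{-1} \beta + \beta \, U_2^{-1} (D^{-1} dD) U_2 + \beta \, U_2^{-1} dU_2.$$
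Using $\beta\alpha\beta^{-1} = \alpha$ in the first term, we find that (\ref{matrixtrace}) equals
$$\tr\big(\alpha (dU_1) U_1^{-1}\big) + \tr\big(\alpha U_2^{-1} (D^{-1}dD) U_2\big) + \tr\big(\alpha U_2^{-1} dU_2\big).$$
The matrices $dU_1$, $dU_2$, and $D^{-1}dD$ have entries in $\Omega^{1,+}_K$. All the other matrices here have entries in $K^+$. Hence the sum is integral.
\end{proof}

\section{Sheaves on spaces of valuations} \label{Sheaves}
Let $B$ be a flat $\cO$-algebra, not necessarily complete or of finite type. Let $S(B)$ be the set of pairs $x = (\fp, \kappa(x)^+)$, where $\fp$ is a prime of $B[1/\pi]$ with residue field $\kappa(x)$, and $\kappa(x)^+$ is a valuation ring which contains the image of $B$ and makes $\kappa(x)$ a valued field. Its topology is generated by the sets $\{|f| \leq |g| \neq 0\}$.

This is the adic spectrum of the Tate ring $B[1/\pi]$, taken with respect to the integral closure of $B$. By \cite[\S 3]{Huber} it is a spectral space, homomorphisms of flat $\cO$-algebras induce spectral maps, and $S(\widehat{B}) \to S(B)$ is a homeomorphism. We will use that sheaf cohomology on spectral spaces commutes with filtered colimits of sheaves, and takes cofiltered limits of spaces along spectral maps to colimits \cite[Tag 0A37]{Stacks}.

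\begin{defn}
Let $\cA^j$ be the inverse image on $S(B)$ of the Zariski sheaf $\Omega^j$ on $\Spec B[1/\pi]$. Let $\cA^{j,+} \subset \cA^j$ be the subsheaf generated by the local sections $a \dlog f_1 \wedge \cdots \wedge \dlog f_j$, where $a, f_i \in \cA^0$, $|a| \leq 1$, and the $f_i$ are invertible. Put $\cQ^j := \cA^j/\cA^{j,+}$.
\end{defn}

This is a sheaf of $B$-modules. A homomorphism $B \to B'$ induces a map from the inverse image of $\cQ^j$ to the sheaf $\cQ^j$ on $S(B')$.

\begin{lem} \label{stalk}
The stalk of $\cQ^j$ at $x$ is $Q^j(\kappa(x))$. In particular $\cQ^j$ and its cohomology groups are $\pi$-power torsion.
\end{lem}

\begin{proof}
Let $A$ be the local ring $B[1/\pi]_\fp$, with maximal ideal $\mathfrak{n}$. The surjection $\cA^j_x = \Omega^j_A \to \Omega^j_{\kappa(x)}$ maps $\cA^{j,+}_x$ onto $\Omega^{j,+}_{\kappa(x)}$. We must show that its kernel $\mathfrak{n}\Omega^j_A + d\mathfrak{n} \wedge \Omega^{j-1}_A$ lies in $\cA^{j,+}_x$.

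A local ring is additively generated by its units. Thus $\Omega^j_A$ is spanned over $A$ by wedge products of logarithmic derivatives of units, and so $\mathfrak{n}\Omega^j_A \subset \cA^{j,+}_x$. If $\lambda$ is such a product of degree $j-1$, and $f \in \mathfrak{n}$, $g \in A$, then
$$g \, df \wedge \lambda = (1+gf) \dlog(1+gf) \wedge \lambda - f \, dg \wedge \lambda \in \cA^{j,+}_x. \qedhere$$
\end{proof}

\subsection{Base change}

\begin{lem} \label{fibers}
Let $B \to B'$ be flat, let $f \colon S(B') \to S(B)$ be the induced map, and let $y \in S(B)$. Then
$$(R^i f_* \cQ^j)_y = H^i\big(S(B' \otimes_B \kappa(y)^+), \cQ^j\big).$$
\end{lem}

\begin{proof}
The intersection $T$ of the quasi-compact open neighborhoods of $y$ is the set of generizations of $y$, and the left side is $H^i(f^{-1}(T), \cQ^j)$. A generization $y'$ has the same prime ideal as $y$. Indeed, $g(y) \neq 0$ implies $g(y') \neq 0$, while $g(y) = 0$ implies $|g(y')| \leq |\pi|^n$ for all $n$. Thus $T$ consists of the points with residue field $\kappa(y)$ whose valuation ring contains $\kappa(y)^+$.

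It follows that $S(B' \otimes_B \kappa(y)^+) \to f^{-1}(T)$ is bijective. The ring $B' \otimes_B \kappa(y)$ is a localization of a quotient of $B'[1/\pi]$. Hence this bijection preserves residue fields, and clearing denominators shows that it is a homeomorphism. It identifies the two sheaves by Lemma \ref{stalk}.
\end{proof}

\begin{prop} \label{etale}
If $B \to B'$ is \'etale then $B' \otimes_B H^i(S(B), \cQ^j) \xrightarrow{\sim} H^i(S(B'), \cQ^j)$.
\end{prop}

\begin{proof}
The flat module $B'$ is a filtered colimit of finite free $B$-modules, so the left side is $H^i(S(B), B' \otimes_B \cQ^j)$. It suffices to prove that $B' \otimes_B \cQ^j \to Rf_*\cQ^j$ is an isomorphism on stalks. By Lemma \ref{fibers} we may assume that $B = K^+$ for a valued field $K$, and we must show that
$$B' \otimes_{K^+} Q^j(K) \xrightarrow{\sim} R\Gamma(S(B'), \cQ^j).$$

Let $\fq$ be a prime of $B'$ containing $\pi$. Then $B'_\fq$ is a valuation ring. The domain $B'_\fq[1/\pi]$ is a localization of the \'etale $K$-algebra $B'[1/\pi]$, so it is one of the residue fields of that algebra. Hence $\fq$ defines a point $x_\fq \in S(B')$. It is the only point with center $\fq$, as valuation rings are maximal for domination.

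The resulting bijection $S(B') \to \Spec B'/\pi$ is continuous, since the preimage of $D(g)$ is $\{|g| \geq 1\}$. It is also open. Indeed, if $f, g \in B'$ and $|f| \leq |g| \neq 0$ at $x_\fq$, then $g$ divides both $f$ and a power of $\pi$ in $B'_\fq$, and this remains true near $\fq$.

By Lemmas \ref{stalk} and \ref{tame}, this homeomorphism identifies $\cQ^j$ with the quasi-coherent sheaf on $\Spec B'$ attached to $B' \otimes_{K^+} Q^j(K)$, which is supported on $\Spec B'/\pi$. The claim follows because $\Spec B'$ is affine.
\end{proof}

\begin{defn} \label{defM}
Let $\cY$ be a flat $\cO$-scheme. For an affine open $\Spec C \subset \cY$ put
$$\cM^j_\cY(\Spec C) := \ker\big(\Omega^j_{C[1/\pi]} \to H^0(S(C), \cQ^j)\big).$$
\end{defn}

Proposition \ref{etale}, applied to open immersions, shows that $\cM^j_\cY$ is a quasi-coherent sheaf. By Lemma \ref{stalk}, a form on the generic fiber of $\Spec C$ is a section of $\cM^j_\cY$ if and only if its pullback along every $\cO$-algebra map $C \to L^+$, with $L$ a valued field, is integral.

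\subsection{Comparison with analytic forms}

\begin{prop} \label{analytic} \leavevmode
\begin{enumerate}[{\normalfont (i)}]
\item The homeomorphism $S(\widehat{B}) \to S(B)$ identifies the two sheaves $\cQ^j$.
\item Let $R$ be a flat $\cO$-algebra, topologically of finite presentation, and let $X$ be the generic fiber of $\Spf R$. On $X = S(R)$ we have $\cQ^j \xrightarrow{\sim} \Omega^j_X/\Omega^{j,+}_X$.
\end{enumerate}
\end{prop}

\begin{proof}
Corresponding residue fields in (i) have the same completion, so (i) follows from Lemmas \ref{stalk} and \ref{completion}.

For (ii), the natural map $\cA^j \to \Omega^j_X$ sends $\cA^{j,+}$ into $\Omega^{j,+}_X$. Fix $x \in X$. Rational functions are dense in the ring of functions on a rational domain, so $\cO_{X,x}$ is the sum of $\cO^+_{X,x}$ and the image of $\cA^0_x$. The $\cO_{X,x}$-module $\Omega^j_{X,x}$ is generated by forms $db_1 \wedge \cdots \wedge db_j$ with $b_i \in R$, and these come from $\cA^{j,+}_x$. This proves surjectivity at $x$.

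For injectivity, use the notation of Lemma \ref{completion} with $K = \kappa(x)$. For each affinoid neighborhood $U$ of $x$, the composite $\cO_X(U) \to \widehat{K} \to N^1[1/\pi]$ is a continuous derivation into a Banach module. It therefore factors through $\Omega^1_X(U)$. We obtain a map $\Omega^j_{X,x} \to N^j[1/\pi]$, and it sends $\Omega^{j,+}_{X,x}$ into $N^j$ by Lemma \ref{completion} (i). The induced map to $N^j[1/\pi]/N^j = \cQ^j_x$ is a left inverse of the map on stalks.
\end{proof}

\section{The projective line and annuli} \label{Line}
In this section we fix a valued field $K$ and a coordinate $t$ on $\PP^1_K$. A \emph{model} is a closed subscheme $\cY$ of a projective space over $K^+$ which is flat over $K^+$, together with an identification of its generic fiber with $\PP^1_K$. Nothing is assumed about its singularities. We have
$$\Omega^j_{\PP^1_K} = (\Omega^j_K \otimes_K \cO_{\PP^1_K}) \oplus (\Omega^{j-1}_K \otimes_K \Omega^1_{\PP^1_K/K}),$$
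and hence $H^1(\PP^1_K, \Omega^j) = \Omega^{j-1}_K$. We will prove the following.

\begin{thm} \label{line}
Let $\cY$ be a model. The restriction map $H^1(\cY, \cM^j_\cY) \to H^1(\PP^1_K, \Omega^j) = \Omega^{j-1}_K$ is injective, and its image is contained in $\Omega^{j-1,+}_K$.
\end{thm}

\subsection{Residues}
As in the reduction theory of Green, Matignon, and Pop \cite{GMP}, we describe a model by means of one rational function.

\begin{lem} \label{twocharts}
Every model admits an affine morphism $\phi \colon \cY \to \PP^1_{K^+}$ whose generic fiber is nonconstant and separable and satisfies $\phi(\infty) = \infty$.
\end{lem}

\begin{proof}
The graded pieces of the homogeneous coordinate ring of $\cY$ are finitely generated and torsion-free, hence free. So the closed fiber has the same Hilbert polynomial as the generic fiber, and it is a curve. By prime avoidance there are forms $F$, $G$ over $K^+$ of the same positive degree with no common zero on the closed fiber. By properness they have no common zero on $\cY$. Then $\phi = F/G$ is affine, and it is nonconstant on $\PP^1_K$ because $\phi^*\cO(1)$ is ample.

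Suppose $\phi$ is inseparable. Some regular function on the curve $\{G \neq 0\} \subset \PP^1_K$ has nonzero derivative. After scaling it is $H/G^n$, where $n \geq 1$ and $H$ is a form over $K^+$. The pair $(F^n + \pi H, G^n)$ has no common zero on the closed fiber, and its ratio has nonzero derivative. We use it in place of $(F,G)$. Finally, $\GL_2(K^+)$ acts transitively on $\PP^1(K)$, so we can arrange that $\phi(\infty) = \infty$.
\end{proof}

Let $L$ be a valued field. For $\eta \in \Omega^{j+1}_{L(z)}$ let $\bar\eta$ be its image in
$$\Omega^{j+1}_{L(z)} \big/ \big(L(z) \otimes_L \Omega^{j+1}_L\big) = \Omega^j_L \otimes_L \Omega^1_{L(z)/L},$$
where $\theta \wedge \nu$ corresponds to $\theta \otimes \nu$. For a closed point $x \in \PP^1_L$, we define $\Res_x \eta \in \Omega^j_L$ by applying the usual $L$-valued residue to the second factor. We use three standard facts about relative $1$-forms on smooth proper curves (see \cite{Tate}). The sum of all residues is zero. The residue of a trace at a point is the sum of the residues above that point. The trace of a form which is regular above a point is regular at that point.

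\begin{lem} \label{residue}
Let $\phi \in L(z)$ be nonconstant and separable, and put $u = \phi(z)$. Suppose $\eta \in \Omega^{j+1}_{L(z)}$ is integral for every extension to $L(z)$ of the Gauss valuation of $L(u)$. Let $y \in \PP^1(L)$, and suppose that outside $\phi^{-1}\{0, \infty\}$ the form $\bar\eta$ is regular except for at most a simple pole at $y$.
\begin{enumerate}[{\normalfont (i)}]
\item If $|\phi(y)| \geq 1$, where $\phi(y) = \infty$ is allowed, then $\sum_{\phi(x) = 0} \Res_x \eta$ is integral.
\item If $|\phi(y)| \leq 1$ then $\sum_{\phi(x) = \infty} \Res_x \eta$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi = \Tr_{L(z)/L(u)} \eta$. Then $\bar\xi$ is the trace of $\bar\eta$, so the two sums are $\Res_{u=0} \xi$ and $\Res_{u = \infty} \xi$. Write $\bar\xi = \theta(u) \otimes \dlog u$ with $\theta(u) \in L(u) \otimes_L \Omega^j_L$. By Theorem \ref{trace} and Lemma \ref{gauss} (i), we have $\theta(u) \in V \otimes_{L^+} \Omega^{j,+}_L$, where $V$ is the Gauss valuation ring.

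Put $c = \phi(y)$. Let $\lambda = 1 - u/c$ in case (i), with $\lambda = 1$ if $c = \infty$, and let $\lambda = 1 - c/u$ in case (ii). In both cases $\lambda \in V$, and $\lambda \bar\eta$ is regular outside $\phi^{-1}\{0,\infty\}$. Hence $\lambda\theta(u)$ is a Laurent polynomial in $u$. Its coefficients are integral by Lemma \ref{gauss} (ii).

In case (i) we have $\lambda^{-1} \in L^+[\![u]\!]$, so all coefficients of the expansion of $\theta(u)$ at $0$ are integral. In case (ii) we have $\lambda^{-1} \in L^+[\![u^{-1}]\!]$, so the same holds at $\infty$. Up to sign, the residue is the constant coefficient of that expansion.
\end{proof}

\subsection{Partial fractions}

\begin{proof}[Proof of Theorem \ref{line}]
Choose $\phi$ as in Lemma \ref{twocharts}. Let $\cY_+$ and $\cY_-$ be the affine opens on which $\phi$ and $\phi^{-1}$, respectively, are regular. Let $K \to L$ be a morphism of valued fields. A point $y \in \PP^1(L)$ extends uniquely to an $L^+$-point of $\cY$. This point lies in $\cY_+$ if and only if $|\phi(y)| \leq 1$, and it lies in $\cY_-$ if and only if $|\phi(y)| \geq 1$. If a form $\omega$ on $\PP^1_K$ is regular at $y$, we write $\omega(y) \in \Omega^j_L$ for its pullback.

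Since $\cM^j_\cY$ is quasi-coherent, each class in $H^1(\cY, \cM^j_\cY)$ is represented by some $\omega \in \cM^j_\cY(\cY_+ \cap \cY_-)$. Thus $\omega$ is regular outside $\phi^{-1}\{0,\infty\}$, and
\begin{equation} \label{hyp}
\omega(y) \text{ is integral whenever } |\phi(y)| = 1.
\end{equation}
Up to sign, the image of the class in $\Omega^{j-1}_K$ is $\rho := \sum_{\phi(x) = 0} \Res_x \omega$. If $j = 0$ we read this as $\rho = 0$. If $j > 0$ then $\rho$ is integral by (\ref{hyp}) and Lemma \ref{residue} (i), applied with $L = K$, $\eta = \omega$, and $y = \infty$. It remains to show that $\omega$ is a coboundary when $\rho = 0$.

Choose $K$-bases $(\theta_m)$ of $\Omega^j_K$ and $(\theta'_n)$ of $\Omega^{j-1}_K$, and write $\omega$ as a finite sum
$$\omega = \sum_m h_m(t) \, \theta_m + \sum_n g_n(t) \, \theta'_n \wedge dt.$$
The zeros of $\phi$ lie in $\mathbb{A}^1_K$. Hence every $h \in K(t)$ is uniquely a sum $h^- + h^+$, where $h^-$ vanishes at $\infty$ and has poles only at zeros of $\phi$, and $h^+$ is regular at the zeros of $\phi$. Decomposing all the $h_m$ and $g_n$ in this way, we get $\omega = \omega^- + \omega^+$.

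The form $\omega^+$ is regular on the generic fiber of $\cY_+$. The condition $\rho = 0$ says that each $g_n^- dt$ has residue zero at $\infty$, where it has at most a simple pole. So $\omega^-$ is regular on the generic fiber of $\cY_-$. We will show that $\omega^{\pm} \in \cM^j_\cY(\cY_\pm)$.

We have $\omega^-(\infty) = 0$, because the $h_m^-$ vanish at $\infty$ and $d(t^{-1})$ pulls back to zero there. Now let $K \to L$ be a morphism of valued fields and let $y \in L$. With a new variable $z$, put
$$\eta := \omega(z) \wedge \dlog(z - y) \in \Omega^{j+1}_{L(z)}.$$
For any extension of the Gauss valuation of $L(\phi(z))$ to $L(z)$ we have $|\phi(z)| = 1$. Thus $\omega(z)$ is integral by (\ref{hyp}), and so is $\eta$. Expanding $\dlog(z-y) = (dz - dy)/(z-y)$ gives
$$\bar\eta = \sum_m \theta_m \otimes \frac{h_m(z) \, dz}{z-y} + \sum_n (\theta'_n \wedge dy) \otimes \frac{g_n(z) \, dz}{z-y}.$$
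As $\phi(\infty) = \infty$, the pair $(\eta, y)$ satisfies the hypotheses of Lemma \ref{residue}.

Let $h$ be one of the $h_m$ or $g_n$. The form $h^-(z)\,dz/(z-y)$ is regular at $\infty$, so the residue theorem gives
\begin{align*}
\sum_{\phi(x) = 0} \Res_x \frac{h(z)\,dz}{z-y} &= -h^-(y) \qquad \text{if } \phi(y) \neq 0, \\
\sum_{\phi(x) = \infty} \Res_x \frac{h(z)\,dz}{z-y} &= -h^+(y) \qquad \text{if } \phi(y) \neq \infty.
\end{align*}
Indeed, only $h^-$ contributes to the first sum and only $h^+$ to the second, and in each case the only remaining pole is $y$. Therefore
\begin{align*}
\omega^-(y) &= -\sum_{\phi(x) = 0} \Res_x \eta \qquad \text{if } |\phi(y)| \geq 1, \\
\omega^+(y) &= -\sum_{\phi(x) = \infty} \Res_x \eta \qquad \text{if } |\phi(y)| \leq 1.
\end{align*}
Both are integral by Lemma \ref{residue}. Hence $\omega^\pm \in \cM^j_\cY(\cY_\pm)$, and $\omega$ is a coboundary.
\end{proof}

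\subsection{Annuli}

\begin{prop} \label{annulus}
Let $0 \neq a \in K^+$ and $B = K^+[s,t]/(st - a)$. The map $(\theta, \theta') \mapsto \theta + \theta' \wedge \dlog t$ induces an isomorphism
$$B \otimes_{K^+} \big(Q^j(K) \oplus Q^{j-1}(K)\big) \xrightarrow{\sim} R\Gamma(S(B), \cQ^j).$$
\end{prop}

\begin{proof}
Put $A = B[1/\pi] = K[t^{\pm 1}]$. The left side is $\Omega^j_A/M$, where
$$M = B \otimes_{K^+} \big(\Omega^{j,+}_K \oplus \Omega^{j-1,+}_K \wedge \dlog t\big).$$
Let $\cZ$ be the blowup of $\Spec B$ in a finitely generated ideal containing a power of $\pi$. We first show that $R\Gamma(\cZ, \cM^j_\cZ) = M$.

\emph{Global sections.} By properness, $H^0(\cZ, \cM^j_\cZ)$ consists of the forms in $\Omega^j_A$ which are integral at every point of $S(B)$. It contains $M$. Conversely, let
$$\omega = \sum_{n \in \mathbb{Z}} t^n(\theta_n + \theta'_n \wedge \dlog t) = \sum_{n \in \mathbb{Z}} a^n s^{-n} (\theta_n + \theta'_n \wedge \dlog a - \theta'_n \wedge \dlog s)$$
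be such a form. The Gauss valuations with respect to $t$ and $s$ both belong to $S(B)$. By Lemma \ref{gauss}, the first shows that $\theta_n$ and $\theta'_n$ are integral. The second shows that $a^n\theta'_n$, and then $a^n\theta_n$, is integral. Using the first statement for $n \geq 0$ and the second for $n < 0$, we get $\omega \in M$.

\emph{Higher cohomology.} Embed $\Spec B$ as the open subscheme $\{U \neq 0\}$ of the conic $\mathcal{P} = \Proj K^+[S,T,U]/(ST - aU^2)$. The generic fiber of $\mathcal{P}$ is $\PP^1_K$, and $t$ extends to the morphism $(T:U) = (aU:S)$ from $\mathcal{P}$ to $\PP^1_{K^+}$. Extend the center of the blowup to an ideal sheaf of finite type on $\mathcal{P}$ containing a power of $\pi$. Its blowup $q \colon \cY \to \mathcal{P}$ is a model, and $\cZ = q^{-1}\{U \neq 0\}$. By Lemma \ref{twocharts}, both $\cY$ and $\cZ$ are unions of two affine opens. So quasi-coherent sheaves on them have no cohomology in degrees at least $2$.

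Cover $\cY$ by the two opens on which $t$ and $t^{-1}$ are regular. For $\theta \in \Omega^{j-1,+}_K$, the \v{C}ech cocycle $\theta \wedge \dlog t$ defines a class in $H^1(\cY, \cM^j_\cY)$ whose image in $\Omega^{j-1}_K$ is $\pm\theta$. By Theorem \ref{line} every class is of this form. As $t$ is regular on $\cZ$, the restriction map
\begin{equation} \label{restriction}
H^1(\cY, \cM^j_\cY) \to H^1(\cZ, \cM^j_\cZ)
\end{equation}
is zero. On the other hand,
$$H^1(\cZ, \cM^j_\cZ) = \varinjlim_n H^1(\cY, \cM^j_\cY \otimes q^*\cO(n)),$$
with transition maps given by $U$. The monomials of degree $n$ generate $q^*\cO(n)$, and $H^1(\cY, -)$ is right exact on quasi-coherent sheaves. It follows that the image of (\ref{restriction}) generates $H^1(\cZ, \cM^j_\cZ)$ as a $B$-module. Hence $H^1(\cZ, \cM^j_\cZ) = 0$.

\emph{Passage to the limit.} Let $\iota \colon \Spec A \to \cZ$ be the generic fiber and put $\cQ_\cZ = \iota_*\Omega^j/\cM^j_\cZ$. This sheaf is supported on $\cZ_0 := V(\pi)$, and we have shown that $R\Gamma(\cZ_0, \cQ_\cZ) = \Omega^j_A/M$.

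Taking centers of valuations gives maps $c_\cZ \colon S(B) \to \cZ_0$. They identify $S(B)$ with the inverse limit of the spaces $\cZ_0$ as the blowup varies. This is the description of the adic spectrum as a Zariski--Riemann space \cite[Ch. II, \S 3 and Appendix A]{FK}. By Definition \ref{defM} we have $\cQ_\cZ \subset c_{\cZ *}\cQ^j$, so the map
$$\varinjlim_{\cZ} \, c_\cZ^{-1} \cQ_\cZ \to \cQ^j$$
is injective. A germ of $\cQ^j$ at $x$ is represented by $\omega/g$ with $\omega \in \Omega^j_A$, $g \in B$, and $g(x) \neq 0$. Choose $n$ with $|\pi^n| \leq |g|$ at $x$. Then $x$ is centered on the affine open $\Spec B[\pi^n/g]$ of the blowup of $(g, \pi^n)$, and $\omega/g$ is regular on the generic fiber of that open. So the map is also surjective. We conclude that
$$H^i(S(B), \cQ^j) = \varinjlim_\cZ H^i(\cZ_0, \cQ_\cZ).$$
This is $\Omega^j_A/M$ for $i = 0$ and zero for $i > 0$.
\end{proof}

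\section{Polystable formal schemes} \label{Polystable}

\subsection{Towers of annuli}

\begin{lem} \label{relative}
Let $B$ be a flat $\cO$-algebra, let $a \in B$ be invertible in $B[1/\pi]$, and put $B' = B[s,t]/(st-a)$. The map $(\theta, \theta') \mapsto \theta + \theta' \wedge \dlog t$ induces isomorphisms
$$B' \otimes_B \big(H^i(S(B), \cQ^j) \oplus H^i(S(B), \cQ^{j-1})\big) \xrightarrow{\sim} H^i(S(B'), \cQ^j).$$
\end{lem}

\begin{proof}
The $B$-module $B'$ is free. Let $f \colon S(B') \to S(B)$ be the induced map. The given formula defines a map $B' \otimes_B (\cQ^j \oplus \cQ^{j-1}) \to Rf_*\cQ^j$. By Lemma \ref{fibers}, its stalk at $y$ is the isomorphism of Proposition \ref{annulus} for $K = \kappa(y)$. Now take cohomology on $S(B)$, which commutes with direct sums.
\end{proof}

For $0 \neq a \in \cO$ put $B_{r,a} = \cO[x_0, \ldots, x_r]/(x_0 \cdots x_r - a)$. Let $B$ be \'etale over a finite tensor product of such rings. Let $t_1, \ldots, t_d$ be the images in $B$ of the variables $x_i$ with $i \geq 1$, taken from all the factors. The $j$-fold wedge products of the $\dlog t_i$ form a basis of $\Omega^j_{B[1/\pi]}$. Let $\Lambda^j_B$ be their span over $B$.

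\begin{prop} \label{charts}
The natural map $\Omega^j_{B[1/\pi]}/\Lambda^j_B \to R\Gamma(S(B), \cQ^j)$ is an isomorphism.
\end{prop}

\begin{proof}
This holds for $B = \cO$, since $S(\cO)$ is one point with residue field $k$. We have $B_{0,a} = \cO$ and
$$B_{r,a} \cong B_{r-1,a}[s,t]/(st - x_0),$$
where $s$ and $t$ correspond to the variables $x_0$ and $x_r$ on the left. So a tensor product of these rings is obtained from $\cO$ by finitely many steps as in Lemma \ref{relative}. At such a step $\Lambda^j_{B'} = B' \otimes_B (\Lambda^j_B \oplus \Lambda^{j-1}_B \wedge \dlog t)$. Hence the statement for $B$ and all $j$ implies the statement for $B'$ and all $j$. Proposition \ref{etale} handles the final \'etale extension.
\end{proof}

\subsection{Proofs of the main results}
We will use that an affine formal scheme which is \'etale over $\Spf \widehat{B}$ is the completion of an \'etale $B$-algebra. This holds because \'etale $B/\pi$-algebras lift to $B$ \cite[Tag 04D1]{Stacks}, and the lift is unique modulo each power of $\pi$.

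\begin{proof}[Proof of Theorem \ref{acyclic}]
We may assume $\fX = \Spf R$. Proposition \ref{analytic} gives an exact sequence
$$0 \to \Omega^{j,+}_X \to \Omega^j_X \to \cQ^j \to 0$$
on the affinoid $X$. The coherent sheaf $\Omega^j_X$ has no higher cohomology by Tate's acyclicity theorem. So it suffices to prove that
\begin{equation} \label{goal}
\Omega^j_X(X) \big/ \Omega^j_{\fX,\log}(\fX) \xrightarrow{\sim} R\Gamma(X, \cQ^j).
\end{equation}

\emph{The case of a chart.} Here $R = \widehat{B}$ with $B$ as in Proposition \ref{charts}. The left side of (\ref{goal}) is
$$(\widehat{B}[1/\pi]/\widehat{B}) \otimes_B \Lambda^j_B = (B[1/\pi]/B) \otimes_B \Lambda^j_B.$$
Thus (\ref{goal}) follows from Propositions \ref{analytic} (i) and \ref{charts}. In particular $\widehat{B} \otimes_B \Lambda^j_B = \Omega^{j,+}_X(X)$, which confirms that the description of $\Omega^j_{\fX,\log}$ does not depend on the coordinates of the chart.

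\emph{The general case.} Choose a surjective \'etale map $\fX' = \Spf R' \to \fX$ from a finite disjoint union of charts, with generic fiber $X'$. Write $R'$ as the completion of an \'etale $R$-algebra $E$. By Propositions \ref{etale} and \ref{analytic} (i),
$$E \otimes_R H^i(X, \cQ^j) = H^i(X', \cQ^j).$$
Each $R/\pi^n \to E/\pi^n$ is faithfully flat, so $N \to E \otimes_R N$ is injective for every $\pi$-power torsion $R$-module $N$. By the case of a chart, $H^i(X, \cQ^j) = 0$ for $i > 0$. Moreover, a form on $X$ maps to zero in $H^0(X, \cQ^j)$ if and only if its pullback lies in $\Omega^j_{\fX',\log}(\fX')$. This happens exactly when the form lies in $\Omega^j_{\fX,\log}(\fX)$.

It remains to show that $\Omega^j_X(X) \to H^0(X, \cQ^j)$ is surjective, and we may check this after tensoring with $E$. We know that $R' \otimes_R \Omega^j_X(X) = \Omega^j_{X'}(X')$ surjects onto $H^0(X', \cQ^j)$. The image of a given $\omega \in \Omega^j_X(X)$ is killed by some $\pi^n$, and $E \to R'/\pi^n$ is surjective. Hence $E \otimes_R \Omega^j_X(X)$ already surjects onto $H^0(X', \cQ^j)$.
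\end{proof}

\begin{proof}[Proof of Theorem \ref{functorial}]
Let $a$ be a local section of $\cO_X^+$. Near any point one of $a$ and $1+a$ is invertible in $\cO_X$, so $da$ is a section of $\Omega^{1,+}_X$. Thus $\Omega^{\bullet,+}_X$ is a sheaf of differential graded subalgebras of $\Omega^\bullet_X$. We filter it by degree. By Theorem \ref{acyclic} the map
$$\Omega^\bullet_{\fX,\log} = \spe_*\Omega^{\bullet,+}_X \to R\spe_* \Omega^{\bullet,+}_X$$
is a filtered quasi-isomorphism, and it respects products. This gives canonical identifications
$$R\Gamma(\fX, \Omega^j_{\fX,\log}) = R\Gamma(X, \Omega^{j,+}_X), \qquad R\Gamma_{\log \mathrm{dR}}(\fX) = R\Gamma(X, \Omega^{\bullet,+}_X).$$

Pullback along $g$ preserves $\cO^+$ and invertible functions. It therefore restricts to a map of differential graded algebras $g^{-1}\Omega^{\bullet,+}_Y \to \Omega^{\bullet,+}_X$. This defines the required maps, and the stated compatibilities hold already for these maps of sheaves.

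If $g$ extends to $f$ then $\spe \circ g = f \circ \spe$, so our maps are induced by the pullback of logarithmic forms along $f$. If $g$ is also an isomorphism, then
$$Rf_*\Omega^j_{\fX,\log} = Rf_* R\spe_* \Omega^{j,+}_X = R\spe_* \Omega^{j,+}_Y = \Omega^j_{\fY,\log}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattice}]
The completion $\fX$ of $\mathcal{X}$ is polystable, and its generic fiber is the analytification of $X$. By the theorem on formal functions, $\mathcal{X}$ and $\fX$ have the same logarithmic Hodge cohomology, and hence the same logarithmic de Rham cohomology. Now apply Theorem \ref{functorial}. The statement about lattices follows from the compatibility with pullback on generic fibers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{special}]
For $0 \neq c \in \fm$, multiplication by $c$ is injective on $\Omega^{j,+}_X$ and on $\Omega^j_{\fX,\log}$. So Theorem \ref{acyclic} gives $R\spe_*(\Omega^{j,+}_X/c) = \Omega^j_{\fX,\log}/c$. Taking the colimit over the principal ideals contained in $\fm$, we get a filtered quasi-isomorphism
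$$R\Gamma(\fX_s, \Omega^\bullet_{\fX,\log}/\fm) \xrightarrow{\sim} R\Gamma(X, \Omega^{\bullet,+}_X/\fm).$$
The right side is a functor of $X$, which proves the first claim.

In degree $j = 0$ we obtain $H^i(\fX_s, \cO_{\fX_s}) \cong H^i(X, \cO_X^+/\fm)$. This isomorphism comes from a map of sheaves of rings, so in residue characteristic $p$ it commutes with the Frobenius $F$. Suppose $\cO/\fm$ is algebraically closed. These groups are finite-dimensional over $\cO/\fm$, so $F - \mathrm{id}$ is surjective on each of them. The Artin--Schreier sequence on $\fX_s$ then gives
$$H^i_{\textnormal{\'et}}(\fX_s, \mathbb{F}_p) = \ker\Big(H^i(X, \cO_X^+/\fm) \xrightarrow{F - \mathrm{id}} H^i(X, \cO_X^+/\fm)\Big),$$
and the right side is again a functor of $X$.
\end{proof}

\end{document}
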